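\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thmtools,thm-restate,enumitem,tikz}
\usepackage[colorlinks=true,allcolors=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\{0,1\}}
\newcommand{\sod}{\textup{\textsc{SoD}}}
\newcommand{\nul}{\textup{\textsf{null}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TFNP}{\textup{\textsf{TFNP}}}
\newcommand{\PLS}{\textup{\textsf{PLS}}}
\newcommand{\PPP}{\textup{\textsf{PPP}}}
\newcommand{\PAP}{\textup{\textsf{PAP}}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Resolution, Sum-of-Squares, and Huge Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

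\begin{document}
\maketitle

\noindent{\bf Abstract.}
G\"o\"os, Hollender, Jain, Maystre, Pires, Robere and Tao proved that low-degree Sherali--Adams needs exponentially large coefficients to simulate Resolution, and asked whether Sum-of-Squares (SOS) needs them too. We prove that it does, and we find how large they must be. For the sink-of-dag principle on an $n\times n$ grid, the optimal magnitude in degree $d\le n^{1/5}$ is $n^{\Theta(n/d)}$. For $n$-variate formulas with width-$w$ Resolution refutations, where $w$ is a large constant, it is $\exp(n^{\Theta(w)})$ in the worst case, even if SOS may use degree $n^{0.99}$.

Two further separations follow. First, SOS with unary coefficients does not $p$-simulate Resolution, whatever degree it uses. Second, in the black-box model, $\PLS$ has no Turing reduction to any search problem whose totality has efficient SOS proofs. This includes $\PPP$ and its multi-collision generalisations.

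\setcounter{tocdepth}{1}
\tableofcontents

\section{Coefficients in Proof Complexity}

This paper separates Resolution from Sum-of-Squares with bounded coefficients (Figure~\ref{fig:systems}) and determines the size of the gap. We state the proof complexity results here. Section~\ref{sec:tfnp} translates them into the language of total search problems.

\subsection{Resolution vs.\ Sum-of-Squares}

Let $F=C_1\land\dots\land C_m$ be an unsatisfiable CNF formula in $n$ variables. A \emph{term} is a product of literals $x_i$ and $1-x_i$. The \emph{axiom} $a_i$ is the term that equals $1$ exactly when $C_i$ is false. We write polynomials as linear combinations of distinct terms, and all identities are between functions on $\B^n$.

\begin{description}
\item[Resolution (Res).] From $C\lor x$ and $D\lor\bar x$ one may infer $C\lor D$, and the aim is to reach the empty clause. \emph{Size} counts the inferences. \emph{Width} is the largest number of literals in a clause.

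\item[Sum-of-Squares (SOS).] A refutation consists of real polynomials $p_i$ and $q_j$ with
\begin{equation}\label{eq:sos}
\sum_{i\in[m]}p_i\,a_i~=~1+\sum_j q_j^2 .
\end{equation}
Its \emph{degree} is the largest of the numbers $\deg p_i+\deg a_i$ and $2\deg q_j$. Its \emph{weight} is $\sum_i\|p_i\|+\sum_j\|q_j\|^2$, where $\|p\|$ is the sum of the magnitudes of the coefficients of $p$.

\item[Sherali--Adams (SA).] Here the sum of squares in \eqref{eq:sos} is replaced by a \emph{conical junta}, that is, a nonnegative combination of terms. A term is its own square, so a degree-$d$ SA refutation is an SOS refutation of degree at most $2d$ with the same multipliers $p_i$.
\end{description}

A width-$w$ Resolution refutation can be turned into an SA refutation of degree $w+1$~\cite{DMR09}. G\"o\"os et al.~\cite[Theorem~1]{GHJ} showed that this has a price: some formulas with constant-width Resolution refutations need coefficients of magnitude $\exp(n^{\Omega(1)})$ in every SA refutation of degree $n^{o(1)}$. The first open problem in their paper asks for the same result for SOS. Our main theorem provides it.

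\begin{restatable}{theorem}{Main}\label{thm:main}
Let $n$ be large and $3\le d\le n^{1/11}$. There is an $n$-variate $3$-CNF formula with $O(n)$ clauses and a Resolution refutation of width $3$ and size $O(n)$, all of whose degree-$d$ SOS refutations contain a coefficient of magnitude $\exp(\Omega(n/d^9))$.
\end{restatable}

For $d=n^{o(1)}$ the bound is $\exp(n^{1-o(1)})$. The large coefficient always occurs in a multiplier $p_i$, so it cannot be avoided by splitting a square into many small ones.

Huge coefficients in SOS were previously exhibited by O'Donnell~\cite{OD17}, Raghavendra and Weitz~\cite{RW17}, and Hakoniemi~\cite{Hak21}, for polynomial systems that do not encode CNF formulas. For CNF formulas, lower bounds on total coefficient size were proved for Nullstellensatz by Potechin and Zhang~\cite{PZ22} and for SA by de Rezende, Potechin and Risse~\cite{dRPR24}. We know of no earlier exponential coefficient bound in SOS for a formula with narrow Resolution refutations.

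In \emph{unary} SOS (uSOS) the coefficients are integers and the size of a proof is the sum of their magnitudes. Weight is then at most the square of size. The next theorem places no restriction on degree, and so shows that uSOS does not $p$-simulate Resolution.

\begin{restatable}{theorem}{Unary}\label{thm:unary}
There are $n$-variate $6$-CNF formulas with Resolution refutations of width $6$ and size $O(n)$, all of whose SOS refutations have weight $\exp(\Omega(n^{1/10}))$.
\end{restatable}

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=3,yscale=1.3]
\node (Res) at (-1,0) {Res};
\node (uSA) at (0,-0.6) {uSA};
\node (SA) at (-0.4,1.3) {SA};
\node (uSOS) at (1,0.8) {uSOS};
\node (SOS) at (0.5,2.1) {SOS};
\draw[->,gray] (Res)--(SA);
\draw[->,gray] (uSA)--(SA);
\draw[->,gray] (uSA)--(uSOS);
\draw[->,gray] (SA)--(SOS);
\draw[->,gray] (uSOS)--(SOS);
\draw[->,dashed] (Res)--node[below left]{\small\cite{GHJ}}(uSA);
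\draw[->,dashed,thick,orange] (Res)--node[above,sloped,pos=0.7]{\small this paper}(uSOS);
\end{tikzpicture}
\caption{A solid arrow points to a system that efficiently simulates its source. A dashed arrow points to one that does not. The system uSA is SA with unary coefficients.}
\label{fig:systems}
\end{figure}

\subsection{Two optimal trade-offs}

The hard formulas express the \emph{sink-of-dag} principle $\sod_{H,W}$ on a grid with $H$ rows and $W$ columns (Section~\ref{sec:defs}). On an $n\times n$ grid, the bound of~\cite[Lemma~3]{GHJ} for SA is $\exp(\Omega(\sqrt n))$ in degree $n^{o(1)}$. We obtain the exact order of the exponent, and it is the same for SOS as for SA.

\begin{restatable}{theorem}{Degree}\label{thm:degree}
There is a constant $d_0$ such that the following holds for large $n$ and $d_0\le d\le n^{1/5}$. In both SA and SOS, the least possible magnitude of the largest coefficient in a degree-$d$ refutation of $\sod_{n,n}$ is $n^{\Theta(n/d)}$.
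\end{restatable}

One can also ask for the worst case over all formulas of a given Resolution width $w$. Coefficients of magnitude $\exp(n^{O(w)})$ always suffice in degree $O(w)$, by~\cite{DMR09} and~\cite[Appendix~A]{GHJ}. We match this upper bound, even against proofs of far higher degree. As far as we know, this is new for SA as well.

\begin{restatable}{theorem}{Width}\label{thm:width}\mbox{}
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item For every $\gamma\in(0,1)$ and every sufficiently large constant $w$, there are $n$-variate CNF formulas with width-$w$ Resolution refutations, all of whose SOS refutations of degree $n^{1-\gamma}$ contain a coefficient of magnitude $\exp(n^{\Omega(\gamma w)})$.
\item For every constant $c\ge1$, there are $n$-variate CNF formulas with Resolution refutations of width $O(\log n)$ and polynomial size, all of whose SOS refutations of degree $n/1600$ contain a coefficient of magnitude at least $\exp(n^c)$.
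\end{enumerate}
\end{restatable}

\subsection{Techniques}

The proof in~\cite{GHJ} passes through the grid in stages. Each stage embeds randomly permuted paths, gains a constant factor from the approximate degree of \textsc{Or}, and merges the paths into a hidden starting point for the next stage. We keep this outline. The step that fails for SOS is the merging. It discards those terms of the conical junta that read the next stage, and terms cannot be discarded from inside a square.

We work on the dual side, as in~\cite{PZ22,dRPR24,HKT24}, and build a signed measure that is nonnegative on low-degree squares and violates the axioms by an exponentially small amount. The grid is cut into \emph{levels}. On one level we take a distribution with $k$ paths and extrapolate it to $k=0$. The result $\sigma$ has active nodes in its first row, yet low-degree polynomials see no path reach its last row. Extrapolation to infeasible parameters is familiar from SOS degree bounds~\cite{Gri01a,Pot19}. Our interpolation points are spaced like squares, as in \v{S}palek's dual polynomial for \textsc{Or}~\cite{Spa08}.

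The measure $\sigma$ is negative on some squares, but only slightly. To repair it, we mix in a branch of small probability $\delta$ on which many paths cross the level and continue into the next. The last of $L$ levels is then reached with probability $\delta^{L-1}$. The danger is that a square can condition on the next level being empty, which would remove the repair. The new idea is to enter the next level at a random \emph{number} of nodes, distributed according to the same interpolation coefficients. A second extrapolation and Cauchy--Schwarz then show that a square cannot be large on the empty level and small on this mixture.

Theorem~\ref{thm:width} adds Razborov's hardness condensation~\cite{Raz16,BN16}. We carry our measure through the condensation by the argument of Grigoriev and Schoenebeck for \textsc{Xor} systems~\cite{Gri01b,Sch08}. Theorem~\ref{thm:unary} uses the standard random restriction of a xorified formula~\cite{Ben09}.

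\section{Consequences for \texorpdfstring{$\TFNP$}{TFNP}}\label{sec:tfnp}

\subsection{Local search vs.\ counting}

An unsatisfiable formula $F$ defines a search problem $S(F)$: given an assignment, find a false clause. Every problem in the black-box class $\TFNP^{dt}$ can be written as $S(F_n)$ for formulas of width $\poly(\log n)$. It lies in $\PLS^{dt}$ exactly when the $F_n$ have Resolution refutations of polylogarithmic width~\cite{BKT14}; see~\cite[\S2]{GHJ} for background. We say that the problem \emph{has efficient SOS proofs} if the $F_n$ have SOS refutations of degree $\poly(\log n)$ and weight $2^{\poly(\log n)}$.

An \emph{efficient Turing reduction} to a problem $R$ is an adaptive algorithm that runs for $\poly(\log n)$ steps. In one step it either reads an input bit, or submits an instance of $R$ and receives a solution. A submitted instance has $2^{\poly(\log n)}$ bits, each computed from the input by a decision tree of depth $\poly(\log n)$. The algorithm must be correct whichever solutions it receives.

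\begin{restatable}{theorem}{Turing}\label{thm:turing}
The $\PLS^{dt}$ problem $S(\sod_{n,n})$ has no efficient Turing reduction to any problem with efficient SOS proofs. In particular, it has none to any problem in $\PPP^{dt}$ or $\PAP^{dt}$.
\end{restatable}

Here $\PAP$ is the class of Jain, Li, Robere and Xun~\cite{JLRX24}. Its complete problem asks for $t$ pigeons in one hole, given a map from $(t-1)N+1$ pigeons to $N$ holes, with $t=\log N$. The case $t=2$ defines $\PPP$. For many-one reductions, $\PLS^{dt}\not\subseteq\PPP^{dt}$ is due to~\cite{GHJ,BT22}, and $\PLS^{dt}\not\subseteq\PAP^{dt}$ to~\cite{JLRX24}. Turing reductions to $\PPP^{dt}$ are strictly more powerful than many-one reductions~\cite{FGPR24}.

\subsection{Open problems}

\begin{enumerate}[label=(\arabic*),noitemsep]
\item How does the trade-off of Theorem~\ref{thm:degree} continue for larger degrees? Do SA and SOS eventually behave differently?
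\item The coefficients in Theorem~\ref{thm:width} have bit length superlinear in the number of variables, but still polynomial in the number of clauses. Hakoniemi's question~\cite{Hak21} therefore remains open: for CNF formulas, are the monomial size and the bit complexity of SOS polynomially related?
\end{enumerate}

\section{Definitions}\label{sec:defs}

\subsection{The sink-of-dag formula}

The \emph{nodes} are the elements of $[H]\times[W]$. A \emph{pointer assignment} gives each node $u=(r,c)$ a value $s_u\in\{0,1,\dots,W\}$. If $s_u=0$ we call $u$ \emph{null}. Otherwise $u$ is \emph{active} and points to $(r+1,s_u)$. We encode pointers by the variables $x_{u,i}=[s_u\ge i]$ for $i\in[W]$, and we abbreviate
\[
x_u\coloneqq x_{u,1},\qquad x_{u,W+1}\coloneqq0,\qquad e_{u,0}\coloneqq1-x_u,\qquad e_{u,i}\coloneqq x_{u,i}(1-x_{u,i+1}).
\]
On a pointer assignment, $e_{u,i}=[s_u=i]$.

\begin{definition}
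The formula $\sod_{H,W}$ is the $3$-CNF with the following axioms.
\begin{itemize}[noitemsep]
\item $1-x_{(1,1)}$. \hfill\emph{(source)}
\item $(1-x_{u,i})\,x_{u,i+1}$ for every node $u$ and $i<W$. \hfill\emph{(order)}
\item $e_{u,i}\,(1-x_{(r+1,i)})$ for $u$ in row $r<H$ and $i\in[W]$. \hfill\emph{(edge)}
\item $x_u$ for $u$ in row $H$. \hfill\emph{(sink)}
\end{itemize}
\end{definition}

It has $HW^2$ variables and $O(HW^2)$ clauses. Every pointer assignment satisfies the order axioms.

A function of pointer assignments is \emph{$d$-local} if it is a linear combination of functions that each depend on at most $d$ nodes. Polynomials of degree $d$ are $d$-local, and locality is preserved when some pointers are fixed. Our construction uses only locality, so it applies equally to the binary encoding of pointers used in~\cite{GHJ}.

\subsection{Pseudo-distributions}

For a signed measure $\Phi$ on a finite set, write $\Phi[f]=\sum_x\Phi(x)f(x)$. Let $\|f\|_\infty=\max_x|f(x)|$, and note that $\|p\|_\infty\le\|p\|$.

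\begin{definition}
A signed measure $\Phi$ on $\B^n$ is a \emph{$(d,\epsilon)$-pseudo-distribution} for $F$ if
\begin{enumerate}[label=(P\arabic*),noitemsep]
\item\label{P1} $\Phi[1]=1$ and $\sum_x|\Phi(x)|\le2$;
\item\label{P2} $\Phi[q^2]\ge0$ whenever $2\deg q\le d$;
\item\label{P3} $|\Phi[fa]|\le\epsilon\|f\|_\infty$ for every axiom $a$, whenever $\deg f+\deg a\le d$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dual}
If $F$ has $n$ variables, $m$ clauses and a $(d,\epsilon)$-pseudo-distribution, then every degree-$d$ SOS refutation of $F$ satisfies $\sum_i\|p_i\|_\infty\ge1/\epsilon$. Hence some $p_i$ has a coefficient of magnitude at least $1/(\epsilon m(2n+1)^d)$.
\end{lemma}
\begin{proof}
Apply $\Phi$ to \eqref{eq:sos}. The right side is at least $1$ and the left side is at most $\epsilon\sum_i\|p_i\|_\infty$. Each $p_i$ has at most $(2n+1)^d$ terms.
\end{proof}

\section{Resolution vs.\ Sum-of-Squares}

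This section contains the proof of our main theorem, which we first recall.
\Main*

All the lower bounds in the paper come from the following lemma.

\begin{lemma}\label{lem:main}
Let $d\ge3$ and $K\ge100$ be integers. Suppose that $W\ge(1+Kd^2)^2$ and that $L\coloneqq\lfloor H/(d+3)\rfloor\ge1$. Then $\sod_{H,W}$ has a $(d,(20/K)^{L-1})$-pseudo-distribution.
\end{lemma}

We fix these parameters until the end of Section~\ref{sec:lb}.

\subsection{Interpolation}

Put $m_i\coloneqq1+Ki^2$ for $i=0,\dots,d$, so that $W\ge m_d^2$.

\begin{lemma}\label{lem:interp}
There are nonzero reals $c_0,\dots,c_d$ such that $g(0)=\sum_ic_i\,g(m_i)$ for every univariate polynomial $g$ of degree at most $d$. They satisfy $c_0>0$ and
\[
\eta\coloneqq\sum_{i\ge1}|c_i|\le 4/K,\qquad\qquad\kappa\coloneqq\sum_{i\ge0}|c_i|\le1.06 .
\]
\end{lemma}
\begin{proof}
Take the Lagrange coefficients $c_i=\prod_{j\ne i}m_j/(m_j-m_i)$. Then
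\[
0<c_0=\prod_{j=1}^d\Big(1+\frac1{Kj^2}\Big)\le e^{\pi^2/(6K)}\le1.02,
\]
and $\prod_jm_j=c_0K^d(d!)^2$. For $i\ge1$ we have
\[
\prod_{0\le j\le d,\ j\ne i}|j^2-i^2|~=~i!\,(d-i)!\cdot\frac{(d+i)!}{2\cdot i!}~\ge~\frac{(d!)^2}2 .
\]
Hence $|c_i|\le2c_0/m_i\le2c_0/(Ki^2)$. Summing over $i\ge1$ gives $\eta\le4/K$, and so $\kappa=c_0+\eta\le1.06$.
\end{proof}

Taking $g=1$ shows that $\sum_ic_i=1$. Below, $(k)_\alpha$ denotes $k(k-1)\cdots(k-\alpha+1)$.

\subsection{A single level}

Cut the grid into $L$ \emph{levels}, each made of at least $d+3$ consecutive rows. Consider one level and number its rows $1,\dots,R$. Call a set $S\subseteq[W]$ \emph{small} if $1\le|S|\le m_d$. For small $S$ and $|S|\le k\le W$, let $\mu_{S,k}$ be the following distribution over pointer assignments to the level.

\begin{enumerate}[noitemsep]
\item Choose independent uniform permutations $\pi_1,\dots,\pi_{R-1}$ of $[W]$. They split the level into $W$ disjoint \emph{lanes}: lane $c$ visits $(1,c)$, $(2,\pi_1(c))$, $(3,\pi_2\pi_1(c))$, and so on.
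\item Choose $Y$ uniformly among the $k$-subsets of $[W]$ that contain $S$.
\item In row $1$, activate the nodes of the lanes in $S$. In rows $2,\dots,R$, activate the nodes of the lanes in $Y$.
\item An active node in a row $r<R$ points to the next node of its lane. An active node in row $R$ has pointer value $1$.
\end{enumerate}
Every outcome satisfies the edge axioms of rows $1,\dots,R-1$, and $(1,c)$ is active for all $c\in S$. We now extrapolate to $k=0$ by defining
\[
\mu_S^i\coloneqq\mu_{S,\,|S|m_i},\qquad\qquad\sigma_S\coloneqq\sum_{i=0}^dc_i\,\mu_S^i .
\]
This makes sense because $|S|m_i\le m_d^2\le W$. Cauchy--Schwarz gives, for every function $f$,
\begin{equation}\label{eq:cs}
\sigma_S[f]^2~\le~\kappa\sum_{i=0}^d|c_i|\,\mu_S^i[f^2].
\end{equation}

We need two properties of $\sigma_S$. The first says that its last row looks empty. It is a dual form of the rerouting argument in~\cite[Claim~1]{GHJ}.

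\begin{lemma}\label{lem:exit}
Let $f$ be a $d$-local function on the level that vanishes whenever row $R$ is entirely null. Then $\sigma_S[f]=0$ for every small $S$.
\end{lemma}
\begin{proof}
Let $z^\circ$ be the assignment $z$ with row $R$ made null. Since $f(z)=f(z)-f(z^\circ)$, linearity lets us assume that $f$ depends on at most $d$ nodes. As $R-2>d$, some row $r\in\{2,\dots,R-1\}$ contains none of them. Fix all the permutations except $\pi_r$.

Let $Y'$ be the set of columns of the active nodes in row $r+1$. Since $\pi_r$ is uniform, under $\mu_{S,k}$ the set $Y'$ is a uniform $k$-set and is independent of $Y$. Row $1$ is now fixed. Each node in rows $2,\dots,r-1$ is determined by one bit $y_c=[c\in Y]$, and each node in rows $r+1,\dots,R$ by one bit $y'_c=[c\in Y']$. Thus $f$ is a multilinear polynomial of degree at most $d$ in these bits, and it vanishes when $y'=0$. After setting $y_c=1$ for $c\in S$, it is a combination of monomials $\prod_{c\in A}y_c\prod_{c\in B}y'_c$ with $A\cap S=\emptyset$ and $B\ne\emptyset$.

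Write $N=|S|$, $\alpha=|A|$ and $\beta=|B|$. The expectation of such a monomial is
\[
\frac{(k-N)_\alpha}{(W-N)_\alpha}\cdot\frac{(k)_\beta}{(W)_\beta}.
\]
This is a polynomial in $k$ of degree at most $d$, and it vanishes at $k=0$ because $\beta\ge1$. By Lemma~\ref{lem:interp}, its values at $k=Nm_i$, weighted by $c_i$, sum to zero. Now average over the fixed permutations.
\end{proof}

The second property says that extrapolating the number of entry nodes to zero leaves nothing at all. We write $\nul$ for an assignment in which every node is null.

\begin{lemma}\label{lem:entry}
Let $f$ be a $d$-local function on the level, and let $T_j$ be a uniform $m_j$-subset of $[W]$. Then $\sum_{j=0}^dc_j\,\E\big[\sigma_{T_j}[f]\big]=f(\nul)$.
\end{lemma}
\begin{proof}
Fix all the permutations, and let $T\subseteq Y$ be the sets of lanes active in row $1$ and in the other rows. Each node is determined by one of the bits $v_c=[c\in T]$ and $y_c=[c\in Y]$. Using $v_cy_c=v_c$, write $f$ as a combination of monomials $\prod_{c\in A}v_c\prod_{c\in B}y_c$ with $A\cap B=\emptyset$ and $\alpha+\beta\le d$, where $\alpha=|A|$ and $\beta=|B|$. The constant term is $f(\nul)$.

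If $T$ is a uniform $N$-set and $Y$ is a uniform $k$-set containing it, the monomial has expectation
\[
(N)_\alpha\,(k-\alpha)_\beta\,/\,(W)_{\alpha+\beta}.
\]
Summing over $k=Nm_i$ with weights $c_i$ substitutes $k=0$. Summing next over $N=m_j$ with weights $c_j$ substitutes $N=0$. We are left with $(0)_\alpha(-\alpha)_\beta/(W)_{\alpha+\beta}$, which is $1$ if $\alpha=\beta=0$ and is $0$ otherwise.
\end{proof}

\subsection{Lower bound for SOS}\label{sec:lb}

\paragraph{Definition of the measure.}
Let $\delta\coloneqq5\eta$, so that $\delta\le20/K\le1/5$. For each level $\ell$ and each small $S$ we define a signed measure $\Phi_{\ell,S}$ on pointer assignments to levels $\ell,\dots,L$. Write $\mu_{\ell,S}^i$ and $\sigma_{\ell,S}$ for the measures above on level $\ell$. When $\sigma_{\ell,S}$ is applied to a function that also reads later levels, those levels are taken to be null.

On the last level we use a true probability distribution,
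\[
\Phi_{L,S}~\coloneqq~\sum_{i=0}^d\frac{|c_i|}\kappa\,\mu^i_{L,S}.
\]
For $\ell<L$ we make two independent random experiments.
\begin{itemize}[noitemsep]
\item Choose $i\in\{1,\dots,d\}$ with probability $|c_i|/\eta$, and then $z\sim\mu^i_{\ell,S}$.
\item Choose $t\in[W]$ uniformly and, independently, $j\in\{0,\dots,d\}$ with probability $|c_j|/\kappa$. Then choose $T$ uniformly among the $m_j$-sets that contain $t$.
\end{itemize}
Let $z^t$ be $z$ with every non-null pointer in its last row changed to $t$. Define
\begin{equation}\label{eq:rec}
\Phi_{\ell,S}[f]~\coloneqq~(1-\delta)\,\sigma_{\ell,S}[f]~+~\delta\;\E_{i,z}\,\E_{t,j,T}\;\Phi_{\ell+1,T}\big[f(z^t,\cdot\,)\big].
\end{equation}
We show that $\Phi\coloneqq\Phi_{1,\{1\}}$ is the pseudo-distribution promised by Lemma~\ref{lem:main}.

\paragraph{The axioms.}
Unrolling \eqref{eq:rec} gives
\[
\Phi~=~\sum_{\ell<L}(1-\delta)\delta^{\ell-1}\,\Theta_\ell~+~\delta^{L-1}\,\Theta_L .
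\]
Here $\Theta_L$ is a probability distribution. For $\ell<L$, the measure $\Theta_\ell$ is an average of measures that fix the levels before $\ell$, place some $\sigma_{\ell,S}$ on level $\ell$, and make the later levels null. Each $\sigma_{\ell,S}$ has total mass $1$ and total variation at most $\kappa$, which proves~\ref{P1}.

Node $(1,1)$ is active throughout the support of every $\Theta_\ell$. Moreover, whenever a level continues into the next one, its last row points to a node $t\in T$, which is active. So the only axioms that can fail on the support of $\Theta_L$ are the sink axioms. For $\ell<L$, the only axioms that can fail on the support of $\Theta_\ell$ are the edge axioms of the last row of level $\ell$.

Let $a$ be such an edge axiom and let $\deg f+\deg a\le d$. Once the other levels are fixed, $fa$ is $d$-local and vanishes when the last row of level $\ell$ is null. Lemma~\ref{lem:exit} gives $\Theta_\ell[fa]=0$. Hence, for every axiom $a$ and every such $f$,
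\[
|\Phi[fa]|~=~\delta^{L-1}\,|\Theta_L[fa]|~\le~(20/K)^{L-1}\|f\|_\infty .
\]
This is~\ref{P3}.

\paragraph{Positivity.}
Property~\ref{P2} follows from a stronger statement, which is the one that supports an induction.

\begin{claim}\label{clm:psd}
For every level $\ell$, every small $S$, and every $(d/2)$-local function $q$ on levels $\ell,\dots,L$,
\[
\Phi_{\ell,S}[q^2]~\ge~\tfrac12\,\sigma_{\ell,S}[q]^2 .
\]
\end{claim}
\begin{proof}
For $\ell=L$ this is \eqref{eq:cs}, since $\kappa^2\le2$. Let $\ell<L$ and assume the claim for $\ell+1$. Abbreviate $\sigma=\sigma_{\ell,S}$ and $\mu^i=\mu^i_{\ell,S}$. We replace $q$ by a function of level $\ell$ alone:
\[
Q(z)~\coloneqq~\kappa\cdot\E_{t,j,T}\Big[\operatorname{sign}(c_j)\cdot\sigma_{\ell+1,T}\big[q(z^t,\cdot\,)\big]\Big].
\]
The map $z\mapsto z^t$ acts on each node separately, so $Q$ is $(d/2)$-local.

\emph{The measure $\sigma$ cannot tell $Q$ from $q$.} Suppose that the last row of $z$ is null. Then $z^t=z$ for all $t$. Given $j$, the set $T$ is a uniform $m_j$-set, so Lemma~\ref{lem:entry} on level $\ell+1$ yields $Q(z)=q(z,\nul)$. Therefore $Q-q(\cdot,\nul)$ and $Q^2-q(\cdot,\nul)^2$ both satisfy the hypothesis of Lemma~\ref{lem:exit}, and
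\begin{equation}\label{eq:same}
\sigma[Q]=\sigma[q],\qquad\qquad\sigma[Q^2]=\sigma[q^2].
\end{equation}

\emph{The continuing branch dominates $Q^2$.} For every $z$, Cauchy--Schwarz and the induction hypothesis give
\[
Q(z)^2~\le~\kappa^2\,\E_{t,j,T}\Big[\sigma_{\ell+1,T}\big[q(z^t,\cdot\,)\big]^2\Big]~\le~2\kappa^2\,\E_{t,j,T}\,\Phi_{\ell+1,T}\big[q(z^t,\cdot\,)^2\big].
\]
Average over $i$ and $z$. For $f=q^2$, the second summand of \eqref{eq:rec} is then at least
\begin{equation}\label{eq:repair}
\frac{\delta}{2\kappa^2\eta}\sum_{i\ge1}|c_i|\,\mu^i[Q^2]~\ge~2\sum_{i\ge1}|c_i|\,\mu^i[Q^2],
\end{equation}
because $\delta=5\eta$ and $\kappa^2\le5/4$.

\emph{Conclusion.} Each $\mu^i[Q^2]$ is nonnegative and $c_0>0$. Using \eqref{eq:same}, \eqref{eq:repair} and then \eqref{eq:cs}, we get
\begin{align*}
\Phi_{\ell,S}[q^2]
&~\ge~(1-\delta)\sum_{i\ge0}c_i\,\mu^i[Q^2]+2\sum_{i\ge1}|c_i|\,\mu^i[Q^2]\\
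&~\ge~(1-\delta)\sum_{i\ge0}|c_i|\,\mu^i[Q^2]
~\ge~\frac{1-\delta}\kappa\,\sigma[Q]^2
~\ge~\tfrac12\,\sigma[q]^2 .\qedhere
\end{align*}
\end{proof}

Lemma~\ref{lem:main} is now proved.

\subsection{Upper bound for Resolution}

We derive the unit clauses $\bar x_u$ one row at a time, starting from the sink axioms in row $H$. Suppose we have them for row $r+1$, and let $u$ lie in row $r$. Resolving them with the edge axioms of $u$ gives $\bar x_{u,W}$ and the clauses $\bar x_{u,i}\lor x_{u,i+1}$ for $i<W$. From these we get $\bar x_{u,W-1},\dots,\bar x_{u,1}$ in turn. Finally, $\bar x_{(1,1)}$ contradicts the source axiom. There are $O(HW^2)$ inferences, and each involves at most three variables.

\begin{corollary}\label{cor:base}
There is a constant $C$ such that for all $d\ge3$ and $n\ge Cd^9$ there is an $n$-variate $3$-CNF formula $G_{n,d}$ with $O(n)$ clauses and the following properties. It has a Resolution refutation with $O(n)$ inferences, each involving at most three variables. It also has a $(d,\exp(-\Omega(n/d^9)))$-pseudo-distribution.
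\end{corollary}
\begin{proof}
Take $\sod_{H,W}$ with $W=(1+100d^2)^2$ and $H=\lfloor n/W^2\rfloor$, padded with unused variables. Apply Lemma~\ref{lem:main} with $K=100$. If $C$ is large enough, then $L-1=\Omega(n/d^9)$.
\end{proof}

Theorem~\ref{thm:main} follows from Corollary~\ref{cor:base} and Lemma~\ref{lem:dual}, since $d\log n=o(n/d^9)$ when $d\le n^{1/11}$.

\section{Proofs of Trade-offs}

\subsection{Degree vs.\ coefficients}

\Degree*

\paragraph{Lower bound.}
A degree-$d$ refutation in either system is an SOS refutation of degree at most $2d$. Apply Lemma~\ref{lem:main} with degree $2d$ and
\[
K=\big\lfloor(\sqrt n-1)/(4d^2)\big\rfloor=\Omega(n^{1/10}).
\]
This gives a $(2d,n^{-\Omega(n/d)})$-pseudo-distribution for $\sod_{n,n}$. Lemma~\ref{lem:dual} loses only a factor $n^{O(d)}$, and $d=o(n/d)$.

\paragraph{Upper bound.}
Let $h\ge1$. Write $f\equiv g$ if $f-g=\sum_ip_ia_i$ with degree $O(h)$ and $\sum_i\|p_i\|\le n^{O(h)}$. Let $X_r\coloneqq\sum_cx_{(r,c)}$. We claim that for $r<r'\le r+h$ there is a conical junta $J$, of degree $O(h)$ and with $\|J\|\le n^{O(h)}$, such that
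\begin{equation}\label{eq:skip}
nX_{r'}-X_r~\equiv~J .
\end{equation}

Fix $u$ in row $r$. Follow pointers from $u$ until a null pointer is read or row $r'$ is reached. Each of the $n^{O(h)}$ possible outcomes $\lambda$ is described by a term $t_\lambda$, which is a product of at most $h$ factors $e_{v,i}$. For every node $v$, telescoping gives
\[
\sum_{i=0}^ne_{v,i}~=~1+\sum_{1\le i<n}(1-x_{v,i})\,x_{v,i+1}~\equiv~1 .
\]
Using this at each step of the process shows that $\sum_\lambda t_\lambda\equiv1$. Now consider $(X_{r'}-x_u)\,t_\lambda$.
\begin{itemize}[noitemsep]
\item If $u$ itself is null, then $x_ut_\lambda=0$, and the product equals $X_{r'}t_\lambda$.
\item If a later node is found to be null, then $t_\lambda$ is a multiple of an edge axiom, and the product is $\equiv0$.
\item If a node $v$ in row $r'$ is reached, then $(1-x_v)t_\lambda$ is a multiple of an edge axiom, and the product is $\equiv\big((X_{r'}-x_v)+(1-x_u)\big)t_\lambda$.
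\end{itemize}
Each case gives a conical junta. Summing over $\lambda$ and over the $n$ nodes $u$ proves \eqref{eq:skip}.

Choose rows $1=r_0<\dots<r_b=n$ with gaps at most $h$ and $b\le\lceil n/h\rceil$. Multiply \eqref{eq:skip} for the pair $(r_j,r_{j+1})$ by $n^j$ and sum over $j$. This writes $n^bX_n-X_1$ as a conical junta plus a combination of axioms. Now $X_n$ is a sum of sink axioms, and $X_1$ plus the source axiom equals $1$ plus a conical junta. Rearranging gives an SA refutation of degree $O(h)$ with coefficients at most $n^{O(h+n/h)}$. Choose $h=\Theta(d)$ so that this degree is at most $d/2$. The refutation is then also a degree-$d$ SOS refutation, and its coefficients are at most $n^{O(n/d)}$. \qed

\subsection{Width vs.\ coefficients}\label{sec:condense}

\Width*

\paragraph{Substitution.}
Let $G=G_{M,D}$ be a formula from Corollary~\ref{cor:base}, in variables $y_1,\dots,y_M$. Let $A_1,\dots,A_M\subseteq[n]$ be sets of size at most $k$. For $x\in\B^n$ define $Ax\in\B^M$ by $(Ax)_i=\bigoplus_{j\in A_i}x_j$. We \emph{encode} a clause of $G$ as follows. Take the at most $3k$ variables $x_j$ that feed into it, and include one clause forbidding each assignment to them that makes it false. The resulting formula is $G\circ A$.

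In each inference of the refutation of $G$, the encoded premises imply the encoded conclusion, and all of them involve at most $3k$ variables in total. By the implicational completeness of Resolution, the inference can be simulated in width $3k$ with $2^{O(k)}$ steps. This may use weakenings, which can be removed at no cost. So $G\circ A$ has $2^{O(k)}M$ clauses and a Resolution refutation of width $3k$ and size $2^{O(k)}M$.

\begin{lemma}\label{lem:condense}
Let $n$ be large and $3\le k\le d$, and suppose that $M\coloneqq\lfloor(n/(200d))^{k/3}\rfloor\ge n^{11}$. Then there is a choice of $A$ for which every degree-$d$ SOS refutation of $G_{M,2d}\circ A$ contains a coefficient of magnitude $\exp(\Omega(M^{2/11}))$.
\end{lemma}
\begin{proof}
Let $b\coloneqq\lfloor3d/k\rfloor$, so that $3\le b\le d$. For $I\subseteq[M]$, let $A_I$ be the symmetric difference of the sets $A_i$ with $i\in I$.

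\emph{Choice of $A$.} We want
\begin{equation}\label{eq:expand}
|A_I|\ge k|I|/3\qquad\text{whenever }|I|\le4b .
\end{equation}
For each $i$, draw $k$ independent uniform elements of $[n]$, and let $A_i$ contain those drawn an odd number of times. A set $I$ of size $j\le4b$ involves $kj\le12d$ draws. If $\rho$ of these repeat an earlier one, then $|A_I|\ge kj-2\rho$. So \eqref{eq:expand} can fail for $I$ only if $\rho>kj/3$, which has probability at most
\[
2^{kj}\,(12d/n)^{kj/3}~=~(96d/n)^{kj/3}.
\]
Since $M(96d/n)^{k/3}\le1/2$, a union bound shows that some $A$ satisfies \eqref{eq:expand}.

Call $I$ \emph{short} if $|I|\le2b$. By \eqref{eq:expand}, the map $I\mapsto A_I$ is injective on short sets, and
\begin{equation}\label{eq:shrink}
|I|\le4b\ \text{ and }\ |A_I|\le d\quad\Longrightarrow\quad|I|\le b .
\end{equation}

\emph{The functional.} Let $\Phi$ be a $(2d,\epsilon)$-pseudo-distribution for $G_{M,2d}$, where
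\[
\epsilon=\exp(-\Omega(M/d^9))\le\exp(-\Omega(M^{2/11})).
\]
Write $\chi_S(x)=(-1)^{\sum_{j\in S}x_j}$, and similarly $\chi_I(y)$, so that $\chi_I(Ax)=\chi_{A_I}(x)$. Define a linear functional on functions of $x$ by
\[
\Psi[\chi_S]~\coloneqq~\begin{cases}\Phi[\chi_I]&\text{if $S=A_I$ for a short $I$,}\\0&\text{otherwise.}\end{cases}
\]
In particular $\Psi[1]=1$.

\emph{Squares.} For sets $S,S'$ of size at most $d/2$, write $S\sim S'$ if $S\sd S'=A_I$ for a short $I$. By \eqref{eq:shrink} such an $I$ has size at most $b$, so $\sim$ is transitive, and hence an equivalence relation. In each class $\mathcal C$ fix a member $S_0$, and write each $S\in\mathcal C$ as $S_0\sd A_{I(S)}$ with $|I(S)|\le b$. Then $\Psi[\chi_S\chi_{S'}]$ equals $\Phi[\chi_{I(S)}\chi_{I(S')}]$ within a class, and $0$ across classes. For $q=\sum_S\hat q(S)\chi_S$ of degree at most $d/2$, property~\ref{P2} gives
\[
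\Psi[q^2]~=~\sum_{\mathcal C}\Phi\Big[\Big(\sum_{S\in\mathcal C}\hat q(S)\chi_{I(S)}\Big)^2\Big]~\ge~0 .
\]

\emph{Axioms.} Let $a=\sum_J\hat a(J)\chi_J$ be an axiom of $G_{M,2d}$, where $|J|\le3$ throughout. Let $|S|\le d$. We claim that
\begin{equation}\label{eq:char}
\big|\Psi[\chi_S\cdot a(Ax)]\big|\le\epsilon .
\end{equation}
If $S=A_I$ for a short $I$, then $|I|\le b$ and every $I\sd J$ is short. The left side is then $|\Phi[\chi_Ia]|$, and~\ref{P3} applies because $b+3\le2d$. Suppose instead that $S$ is not of this form. If $S\sd A_J=A_{I'}$ for a short $I'$, then $S=A_{I'\sd J}$, and $I'\sd J$ is short by \eqref{eq:shrink}, a contradiction. So in this case the left side is $0$.

Now let $a'$ be an axiom in the encoding of $a$, and let $p$ be its multiplier in a degree-$d$ refutation. Then $pa'=pa'\cdot a(Ax)$. The Fourier coefficients of a term have total magnitude at most $1$, so those of $pa'$ have total magnitude at most $\|p\|$. By \eqref{eq:char}, $|\Psi[pa']|\le\epsilon\|p\|$.

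Applying $\Psi$ to the refutation gives $\sum_i\|p_i\|\ge1/\epsilon$. The multipliers have at most $2^{O(k)}M\cdot3^n=\exp(o(M^{2/11}))$ coefficients in total, and the lemma follows.
\end{proof}

For part (a) of Theorem~\ref{thm:width}, take $k=\lfloor w/3\rfloor$ and $d=\lfloor n^{1-\gamma}\rfloor$. Then $M=n^{\Omega(\gamma w)}$, and $M\ge n^{11}$ once $k\ge34/\gamma$ and $n$ is large. For part (b), take $d=\lfloor n/1600\rfloor$ and $k=\lceil11(c+1)\log_2n\rceil$. Then $n^{11(c+1)}\le M\le n^{O(c)}$. \qed

\section{Two Further Separations}

\subsection{Resolution vs.\ unary SOS}

\Unary*

\begin{proof}
Let $G=G_{M,d}$ with $d=\lfloor M^{1/10}\rfloor$. It has a $(d,\epsilon)$-pseudo-distribution $\Phi$ with $\epsilon=\exp(-\Omega(M^{1/10}))$. Let $F=G\circ A$, where $A_1,\dots,A_M$ are disjoint pairs and $n=2M$. The Resolution upper bound was shown in Section~\ref{sec:condense}.

Take any SOS refutation of $F$. Let $h=\lfloor d/2\rfloor$. Split each of its polynomials as $p=p^{\rm lo}+p^{\rm hi}$, where $p^{\rm lo}$ collects the terms that touch at most $h$ pairs.

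Apply the following random substitution $\rho$. In each pair $A_i$, fix a random one of the two variables to a random bit. Replace the other by $y_i$ or $1-y_i$, so that the parity of the pair is $y_i$. Every axiom of $F$ becomes $0$ or an axiom of $G$, and each $p^{\rm lo}|_\rho$ has degree at most $h$. A term is set to $0$ with probability at least $1/4$ by each pair that it touches, independently. Hence
\[
\E\big\|p^{\rm hi}|_\rho\big\|_\infty~\le~\theta\|p\|,\qquad\text{where }\theta\coloneqq(3/4)^h .
\]
Since $h+3\le d$ for large $M$, properties \ref{P1}--\ref{P3} give
\[
\Phi\big[(p_ia_i)|_\rho\big]\le\epsilon\|p_i\|+2\big\|p_i^{\rm hi}|_\rho\big\|_\infty,
\qquad\quad
\Phi\big[q_j^2|_\rho\big]\ge-4\|q_j\|\,\big\|q_j^{\rm hi}|_\rho\big\|_\infty .
\]
The second bound uses $q^2=(q^{\rm lo})^2+q^{\rm hi}(2q^{\rm lo}+q^{\rm hi})$. Apply $\Phi$ to the substituted identity \eqref{eq:sos} and average over $\rho$. We obtain
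\[
1~\le~(\epsilon+4\theta)\Big(\sum_i\|p_i\|+\sum_j\|q_j\|^2\Big),
\]
and $\epsilon+4\theta=\exp(-\Omega(n^{1/10}))$.
\end{proof}

\subsection{\texorpdfstring{$\PLS$}{PLS} vs.\ Turing reductions}

\Turing*

\begin{proof}
Write $f\succeq g$ if $f-g$ is a sum of squares of polynomials of degree $\poly(\log n)$.

\emph{One oracle call.} Let $\sum_op_ob_o=1+\sum_jq_j^2$ be an efficient refutation of a formula with axioms $b_o$, and let $w\ge1$ bound its weight. For any term $t$, both $1-t=(1-t)^2$ and $1+t=1+t^2$ are sums of squares. So $w\succeq p_o$. Multiplying by $b_o=b_o^2$ and summing over $o$ gives
\begin{equation}\label{eq:normal}
w\sum_ob_o~\succeq~1 .
\end{equation}
(This is an SOS analogue of a normal form for SA from~\cite{FGGR22}.) The relation \eqref{eq:normal} remains true when decision trees of depth $\poly(\log n)$ are substituted for the variables.

\emph{The whole reduction.} Suppose that an efficient Turing reduction exists. Let it run for at most $T$ steps, and let $w=2^{\poly(\log n)}$ bound the weights for all the instances that it submits. We may assume that the oracle answers with a false clause $o$, since this determines a solution.

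For a partial run $\tau$, let $v_\tau(x)\in\B$ indicate that all the answers recorded in $\tau$ are valid on input $x$. This function has degree $\poly(\log n)$. If the next step reads a bit, then $v_{\tau0}+v_{\tau1}=v_\tau$. If it calls the oracle, then multiplying \eqref{eq:normal} by $v_\tau=v_\tau^2$ gives $w\sum_ov_{\tau o}\succeq v_\tau$. Summing these relations over the tree of runs, with the appropriate powers of $w$, gives
\[
w^T\sum_{\tau\text{ complete}}v_\tau~\succeq~1 .
\]
A complete run $\tau$ outputs an axiom $a$ of $\sod_{n,n}$, and correctness means that $v_\tau=v_\tau a$. There are $2^{\poly(\log n)}$ runs. We have therefore found an SOS refutation of $\sod_{n,n}$ of degree $\poly(\log n)$ with $\sum_i\|p_i\|_\infty\le2^{\poly(\log n)}$. This contradicts Lemmas~\ref{lem:dual} and~\ref{lem:main}, applied with $K=100$.

\emph{Pigeonhole principles.} It remains to give efficient SOS proofs for the $t$-collision problem with $2\le t\le\poly(\log N)$. For $t=2$ the argument is well known~\cite{GHP02}. The hole of each pigeon is written in binary, with every string naming some hole. The number $\ell_h$ of pigeons in hole $h$ is then a polynomial of degree $O(\log N)$, and $\binom{\ell_h}t$ is the sum of the axioms that forbid $t$ pigeons in $h$.

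Let $\lambda_0,\dots,\lambda_{t-1}$ be the Lagrange basis polynomials for the points $0,\dots,t-1$. The univariate polynomial $t-1-\ell-\sum_j(t-1-j)\lambda_j(\ell)^2$ vanishes at all these points. It therefore equals $\binom\ell t\,g(\ell)$, where $g$ has degree $O(t)$ and coefficients of magnitude $2^{\poly(t)}$. Since $\sum_h(t-1-\ell_h)=-1$, summing over the holes gives
\[
-\sum_hg(\ell_h)\binom{\ell_h}t~=~1+\sum_{h,j}(t-1-j)\,\lambda_j(\ell_h)^2 .
\]
This is a refutation of degree $\poly(\log N)$ and weight $2^{\poly(\log N)}$.
\end{proof}

\end{document}
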